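\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Harm}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{property}{Property}

\title{Subsequential Scaling Limits for the Self-Organized Critical State\\ of Activated Random Walks on $\Z^2$ and $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary state of driven-dissipative activated random walks in a box of $\Z^d$, for $d=2,3$ and any sleep rate.
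We prove that its density fluctuations have non-degenerate subsequential scaling limits.
One exponent $\zeta$ governs all their moments and the remixing time, and $\zeta\geqslant(4-d)/3$.
\end{abstract}

\section{Introduction}

A sandpile that is fed slowly and loses mass through its boundary settles in a random state which is believed to be critical, although no parameter has been tuned.
For sandpiles with random toppling rules, the physics literature describes this state in detail.
Its fluctuations should have a continuum limit, and below four dimensions they should be governed by a single anomalous exponent, the one of an elastic interface about to be torn from a random medium~\cite{LW}.

We consider Activated Random Walks (ARW).
Active particles perform random walks and fall asleep at rate $\lambda$ when alone, and a sleeping particle wakes up when another one arrives.
In the driven-dissipative version, particles are added to a box one at a time and are lost when they leave it.

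Rolla and Sidoravicius~\cite{RS} proved that the conservative system on $\Z$ has an absorbing-state phase transition, and named the critical behavior, with its exponents and scaling relations, as the main goal of the subject.
The critical density is now known to lie in $(0,1)$ in every dimension~\cite{ST,StT,HRR,AFG}, and not to depend on the ergodic initial state~\cite{RSZ}.
On $\Z$ it equals the density selected by the driven-dissipative dynamics~\cite{HJJ}.
Much less is known about fluctuations.
A scaling limit has been found on the complete graph~\cite{JKM}.
On an interval, Johnson, Junge and Meisel~\cite{JJM} proved that fluctuations and remixing time are sublinear, and conjectured that they share their exponent with the avalanches.
We know of no earlier result that gives a scaling limit or a relation between exponents for this state in dimension two or three.
\medskip

The natural object is the \emph{potential} of the centered configuration, obtained by applying the Green's function of the box.
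It plays the role of the height of the interface.
In a box of side $L$ it should be of order $L^\zeta$, so that the number of particles in a smooth macroscopic window fluctuates by $L^{d-2+\zeta}$.
Narayan and Fisher~\cite{NF} predicted $\zeta=(4-d)/3$.
Later field theory gave a positive correction~\cite{CLW}, and simulations of the interface give $\zeta\approx0.753$ for $d=2$ and $\zeta\approx0.355$ for $d=3$~\cite{RHK}.

For $d=2,3$ and every $\lambda$ we prove three things.
Along a sequence of scales, the normalized potential converges to a non-degenerate H\"older random field.
At those scales, the same normalization gives the order of all its moments and of the time needed to forget a stationary initial state.
Finally, the Narayan--Fisher value is a lower bound for $\zeta$.

These results fall short of the full picture.
We do not prove that the limit is unique, and $\zeta$ is defined by an upper limit.
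Nor do we prove hyperuniformity~\cite{HL,LS}, which corresponds to $\zeta<(4-d)/2$.

\paragraph{About the proof.}
No exact solution is available, so we compare the system with itself at smaller scales.
A compactness argument shows that a large fluctuation of the potential forces \emph{many} disjoint sub-boxes to be atypical at once.
We make these sub-boxes independent by guessing the flux through their boundaries.
A first-moment bound at the smaller scales then yields all moments at the larger one, and the unknown normalization takes care of itself.

Several ideas come from elsewhere.
The compactness argument is in the style of Avellaneda--Lin~\cite{AL} and Simon~\cite{Si}.
A union bound over boundary fluxes is used on $\Z$ in~\cite{JJM}.
Lemma~\ref{lem:floor} is a version of the principle of~\cite{HJJM} that a stabilization which visits every site is nearly stationary.
The lower bound on $\zeta$ follows the pattern of~\cite{CCFS,NP}, with an enhancement step in the spirit of~\cite{AG,Ta}.
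Subsequential limits with an unknown normalization were obtained for Liouville first-passage percolation in~\cite{DD}.
Exponent relations for interfaces in \emph{equilibrium} are proved in~\cite{DEHP}; they rely on energy minimization, which is absent here.
\medskip

Section~\ref{sec:results} defines the model and states the results, and Section~\ref{sec:DF} sets up the Diaconis--Fulton representation.
Section~\ref{sec:strategy} outlines the main estimate, which is proved in Section~\ref{sec:tight}.
Section~\ref{sec:lower} bounds the exponent from below, and Section~\ref{sec:limit} treats the scaling limit and the dynamics.
Section~\ref{sec:conclusion} lists what remains open.

\section{The model and results}
\label{sec:results}

\paragraph{The driven-dissipative chain.}
Fix $d\in\{2,3\}$ and $\lambda\in(0,\infty)$, and put $q=\lambda/(1+\lambda)$.
Constants $c,C$ may depend on $d$ and $\lambda$.
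Let $V\subset\Z^d$ be finite.
Each active particle jumps at rate $1$ to a uniformly chosen neighbor, and is removed if it leaves $V$.
An active particle that is alone falls asleep at rate $\lambda$, and it wakes up when another particle arrives.
The evolution a.s.\ ends in a configuration of sleeping particles, which we identify with an element $S$ of $\{0,1\}^V$.

A step of the chain adds an active particle and stabilizes.
Levine and Liang~\cite{LL} proved that its stationary law $\pi_V$ is invariant under addition at any given site, and that stabilizing one active particle per site produces an exact sample of $\pi_V$.
By the Abelian property,
\begin{equation}
\label{eq:LL}
\text{stabilizing any fixed active configuration $\xi\geqslant1$ on $V$ produces a sample of $\pi_V$.}
\end{equation}

\paragraph{The potential.}
Functions on $V$ are extended by zero.
Let $\Lap f(x)=f(x)-\frac1{2d}\sum_{y\sim x}f(y)$, and let $G_V$ be the inverse of $\Lap$ on $V$, that is, the Green's function of the killed walk.
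We write $\|\cdot\|$ for the supremum norm, $|x-x'|$ for the $\ell^\infty$ distance, and $\av f_V$ for the average of $f$ over $V$.
For $S$ with law $\pi_V$ and mean $\bar S_V$, the \emph{potential} is
\[
\Phi_V=G_V(S-\bar S_V).
\]
Let $B_L=\{1,\dots,L\}^d$, call its translates \emph{cubes}, and write $\Phi_L=\Phi_{B_L}$.
Define
\[
h(L)=\E\big|\av{\Phi_L}_{B_L}\big|,
\qquad
H(t)=\max_{1\leqslant r\leqslant t}\,(t/r)^{1/4}h(r),
\qquad
\zeta=\limsup_{L\to\infty}\frac{\log h(L)}{\log L}.
\]
We call $L$ a \emph{regular scale} if $h(L)=H(L)$.
Since $h(1)>0$ and $\|G_{B_L}1\|\leqslant CL^2$, we have $ct^{1/4}\leqslant H(t)\leqslant Ct^2$.
Fix $\eta=1/100$, and for $w$ vanishing outside $B_L$ put
\[
[w]=\max_{x\neq x'\in\Z^d}|w(x)-w(x')|\Big(\frac L{|x-x'|}\Big)^\eta\ \geqslant\ \|w\|.
\]

\begin{theo}
\label{theo:limit}
For $d=2,3$ and every $\lambda\in(0,\infty)$ the following hold.
\begin{itemize}
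\item[(a)] For each $p\geqslant1$ there is $C_p$ such that $\E[\Phi_L]^p\leqslant C_pH(L)^p$ for all $L$.
\item[(b)] For all large $J$, at least $cJ$ of the intervals $(2^{j-1},2^j]$, $j\leqslant J$, contain a regular scale.
\item[(c)] Along the regular scales, the multilinear interpolations of $x\mapsto\Phi_L\big((L+1)x\big)/h(L)$ are tight in $C([0,1]^d)$.
Every limit point $\Phi_\infty$ is centered, vanishes on the boundary, has an $\eta$-H\"older norm with finite moments of all orders, and satisfies $\E|\int\Phi_\infty|=1$.
\end{itemize}
\end{theo}

Since $\Lap\Phi_L=S-\bar S$, along a convergent subsequence we get, for all $f\in C_c^\infty((0,1)^d)$,
\begin{equation}
\label{eq:density}
\frac1{L^{d-2}h(L)}\sum_xf\Big(\frac x{L+1}\Big)\big(S(x)-\bar S(x)\big)
\ \Longrightarrow\ -\frac1{2d}\int\Phi_\infty\,\Delta f .
\end{equation}
This limit is not identically zero, because a harmonic function that vanishes on the boundary vanishes everywhere.

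\begin{theo}
\label{theo:exponent}
As $L\to\infty$,
\[
L^{(4-d)/3-o(1)}\leqslant H(L)\leqslant L^{\zeta+o(1)}.
\]
In particular $\zeta\geqslant(4-d)/3$.
Moreover, $\limsup_L\log\E\|\Phi_L\|^p/\log L=p\zeta$ for every $p\geqslant1$.
\end{theo}

So, for some $f$ and along a subsequence, the sum in~\eqref{eq:density} has variance at least $L^{4/3-o(1)}$ in the plane and $L^{8/3-o(1)}$ in space.
Both exceed the surface order $L^{d-1}$.

\paragraph{Remixing.}
A \emph{round} of boundary driving adds to each $x\in B_L$ as many particles as $x$ has neighbors outside $B_L$, and stabilizes.
Let $P^t(S,\cdot)$ be the law after $t$ rounds started from $S$.
With $S$ sampled from $\pi=\pi_{B_L}$, let
\[
T_L(\varepsilon)=\min\big\{t:\ \E\|P^t(S,\cdot)-\pi\|_{\mathrm{TV}}\leqslant\varepsilon\big\}.
\]

\begin{theo}
\label{theo:remix}
For small enough $\varepsilon>0$ and large $L$, we have $T_L(\varepsilon)\leqslant C_\varepsilon H(L)$, and $T_L(\varepsilon)\geqslant cH(L)$ if $L$ is regular.
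Hence
\[
\limsup_{L\to\infty}\frac{\log T_L(\varepsilon)}{\log L}=\zeta .
\]
Furthermore, under $\pi$, a particle added at the center causes a jump at distance at least $L/8$ with probability at least $c/(L^{d-2}H(L))$.
\end{theo}

\section{The Diaconis--Fulton representation}
\label{sec:DF}

We use the site-wise construction of~\cite{DF,RS}, in a form that counts jumps only and allows negative masses.

\paragraph{Representation.}
For $x\in V$, let $z(x,k)$, $k\geqslant1$, be uniform neighbors of $x$, and let $s(x,k)$, $k\geqslant0$, be Bernoulli variables of mean $q$, all independent.
These are the \emph{instructions}.
The $k$-th jump from $x$ goes to $z(x,k)$.
When $s(x,k)=1$ we say that $x$ has a \emph{pin} at level $k$.
A pin stands for the presence of a sleep instruction between the $k$-th and the next jump instruction.
Let $J_{yx}(n)=\#\{k\leqslant n:z(y,k)=x\}$.

Given a \emph{load} $\xi\in\Z^V$ and an \emph{odometer} $v\in\N_0^V$, the mass at $x$ is
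\[
m_v(x)=\xi(x)-v(x)+\sum_{y\in V}J_{yx}(v(y)).
\]
Toppling $x$ increases $v(x)$ by one, and is \emph{legal} if $m_v(x)>s(x,v(x))$.
The odometer is \emph{stable} if no toppling is legal.

Put $\varphi_V=G_V1$.
By the law of large numbers, $\lfloor n\varphi_V\rfloor$ is a.s.\ stable for all large $n$.
If $v\leqslant w$, $w$ is stable, and toppling $x$ is legal at $v$, then $v(x)<w(x)$.
Hence legal topplings from $0$, in any order, end at the least stable odometer $u^\xi$.
We write $S^\xi=m_{u^\xi}$.
For $\xi\geqslant0$ this is the ARW stabilization of the active configuration $\xi$.
A particle initially asleep at $x$ is encoded by setting $s(x,0)=1$.

\paragraph{Properties.}
Let $\F_a$ be generated by the instructions $z(x,k)$ and $s(x,k)$ with $k\leqslant a(x)$.
A random odometer $v$ is \emph{stopping} if $\{v=a\}\in\F_a$ for all $a$.
The odometer $u^\xi$ is stopping, and so is the maximum of two stopping odometers.

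\begin{property}
\label{p:mono}
$u^\xi$ is non-decreasing in $\xi$ and non-increasing in the pins.
\end{property}
\begin{property}
\label{p:restrict}
If $Q\subset V$ and $u=u^\xi$, then $u|_Q$ is the least stable odometer in $Q$ for the load $\xi+\sum_{y\in V\setminus Q}J_{y\,\cdot}(u(y))$.
\end{property}
\begin{property}
\label{p:green}
For every $v$ we have $v=G_V(\xi-m_v)+M_v$, where
\[
M_v(x)=\sum_{y\in V}\sum_{k=1}^{v(y)}\varepsilon^x_{y,k},
\qquad
\varepsilon^x_{y,k}=G_V(x,z(y,k))-\frac1{2d}\sum_{z\sim y}G_V(x,z).
\]
\end{property}

\begin{proof}
Property~\ref{p:mono} follows from minimality.
So does Property~\ref{p:restrict}, since lowering $u$ inside $Q$ can only lower the mass outside $Q$.
For Property~\ref{p:green}, the $k$-th jump from $y$ changes $G_Vm(x)$ by $\varepsilon^x_{y,k}-\mathbf 1_{x=y}$.
\end{proof}

\paragraph{Consequences.}
An event holds \emph{with overwhelming probability} (w.o.p.) if, for each $n$, it fails with probability at most $C_nL^{-n}$, uniformly in all other parameters.
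All estimates below are for large $L$.

\begin{lemma}[Jump noise]
\label{lem:noise}
Let $u,v$ be stopping odometers in a cube $Q$ of side at most $L$.
Then w.o.p.
\[
\|M_u-M_v\|\leqslant\big(\|u-v\|\vee L^{1/4}\big)^{3/5}.
\]
\end{lemma}

\begin{proof}
Passing through $u\vee v$, it suffices to prove half of this bound when $u\leqslant v$.
Fix $x\in Q$ and $D=2^iL^{1/4}$ with $i\geqslant0$, put $\theta=\pm D^{-1/2}$, and let
\[
Z_a=\prod_{y\in Q}\prod_{k\leqslant a(y)}\frac{\exp(\theta\varepsilon^x_{y,k})}{\E\exp(\theta\varepsilon^x_{y,k})}.
\]
For every deterministic odometer $N$,
\[
\sum_{a\leqslant b\leqslant N}\E\Big[\frac{Z_b}{Z_a};u=a,v=b\Big]
=\sum_{a\leqslant b\leqslant N}\E\Big[\frac{Z_N}{Z_a};u=a,v=b\Big]
\leqslant\sum_{a\leqslant N}\E\Big[\frac{Z_N}{Z_a};u=a\Big]\leqslant1,
\]
so $\E[Z_v/Z_u]\leqslant1$.
We have $|\varepsilon^x_{y,k}|\leqslant G_Q(x,x)\leqslant C\log L$.
The Dirichlet energy of $G_Q(x,\cdot)$ gives $\sum_y\E(\varepsilon^x_{y,1})^2\leqslant2G_Q(x,x)$.
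Therefore, when $\|v-u\|\leqslant D$,
\[
\log(Z_v/Z_u)\geqslant\theta(M_v-M_u)(x)-C\log L .
\]
By Markov's inequality, the probability that $\|v-u\|\leqslant D$ and $|M_v-M_u|(x)>D^{3/5}/4$ is at most $2\exp(C\log L-D^{1/10}/4)$.
Sum over $x$ and $i$.
\end{proof}

The next lemma extends~\eqref{eq:LL} to loads that are only slightly above the stationary density.

\begin{lemma}[Sampling with a small odometer]
\label{lem:floor}
Let $Q$ be a cube of side at most $L$, let $D\geqslant L^{1/4}$, and let $\xi$ be a load such that $\psi=G_Q(\xi-\bar S_Q)$ takes values in $[D/2,2D]$ on $Q$.
The instructions can be coupled with a sample $S$ of $\pi_Q$, with potential $\Phi_Q$, so that w.o.p.
\[
\|\Phi_Q\|\leqslant D/4\quad\Longrightarrow\quad S^\xi=S\ \text{ and }\ \|u^\xi-(\psi-\Phi_Q)\|\leqslant3D^{3/5}.
\]
\end{lemma}

\begin{proof}
Start from an auxiliary array of instructions and put $n=1+\|\xi\|$.
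Let $u=u^{\xi+n}$ and $S=S^{\xi+n}$, which has law $\pi_Q$ by~\eqref{eq:LL}.
Let $f$ be the least stable odometer for the constant load $n$ when all pins are ignored.
It removes exactly $n$ particles from each site.
It is also stopping and does not depend on the pins.
So the instructions above $f$ form an array with the original law, and this is the array of the statement.
For this array and the load $\xi$, an odometer $v$ is stable if and only if $f+v$ is stable for the auxiliary array and the load $\xi+n$.

By Property~\ref{p:green}, $u-f=\psi-\Phi_Q+M_u-M_f$.
If $\|\Phi_Q\|\leqslant D/4$, Lemma~\ref{lem:noise} gives $\|u-f\|\leqslant4D$, and then $\|M_u-M_f\|\leqslant3D^{3/5}<D/4$.
Thus $u\geqslant f$, and minimality gives $u-f=u^\xi$.
\end{proof}

On $V=B_L$ such loads exist for every $D$.
Take $\xi=2d\,\Lap\big\lfloor(G_V\bar S_V+D)/2d\big\rfloor$, where the function in brackets is extended by zero outside $V$.
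This load is integer-valued, and $|\psi-D|\leqslant2d$ on $V$.
We call it the \emph{flat load of height $D$}.
For this load the odometer is close to $D-\Phi_L$, which is the sense in which the potential is the height of an interface.

\section{Strategy for tightness}
\label{sec:strategy}

We take two independent stationary samples and study the difference $w$ of their potentials.
This removes the mean density profile, which we do not know.

Look at $w$ around the pair of points where its H\"older norm is attained.
At that scale $w$ cannot be nearly harmonic, since a harmonic function of sublinear growth is constant.
A bounded number of small cubes cannot account for the failure, since points are removable singularities when $d\geqslant2$.
Hence \emph{many} small cubes carry an atypical mass in one of the two samples.

Each sample is the outcome of a stabilization whose odometer is nearly $D-\Phi_L$.
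The flux into a small cube is therefore determined by the potential on its boundary.
This flux depends on the instructions inside the cube, so we have to \emph{guess} it.
The guess consists of the other sample and a rough approximation of $w$.
Because $w$ is H\"older continuous, the number of possible guesses is only polynomial in the ratio of scales.
For a fixed guess the cubes are independent and nearly stationary, and the product of their probabilities beats the number of guesses.

The height $D$ has to be chosen with some care.
It must exceed the fluctuations, so that Lemma~\ref{lem:floor} applies, while the jump noise $D^{3/5}$ must stay below them.

\section{Tightness of the potential}
\label{sec:tight}

Let $V=B_L$ and $\Phi=\Phi_L$.
For a cube $Q\subset V$ with outer boundary $\partial Q$, let $\Harm_Qf$ be the harmonic extension to $Q$ of $f|_{\partial Q}$, so that $G_Q\Lap f=f-\Harm_Qf$ on $Q$.
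Put
\[
\mu_Q=G_Q(\bar S_V-\bar S_Q),
\qquad
A=A(L)=L^{1/4}\vee\max_{\ell\leqslant L}\E\|\Phi_\ell\| .
\]

Given $D\geqslant L^{1/4}$, let $\xi$ be the flat load of height $D$, and couple $\Phi$ with an array of instructions by Lemma~\ref{lem:floor}.
Call the coupling \emph{good} if $\|\Phi\|\leqslant D/4$, the conclusion of that lemma holds, and $|J_{yx}(k)-k/2d|\leqslant D^{3/5}$ for all $y\in V$, $x\sim y$ and $k\leqslant2D$.
By Hoeffding's inequality, w.o.p.\ the coupling is good whenever $\|\Phi\|\leqslant D/4$.

\begin{lemma}[Localization]
\label{lem:local}
There is a constant $C_1$ with the following property.
For every cube $Q\subset V$, function $b:\Z^d\to\R$ and number $e\geqslant D^{3/5}$, there are random functions $\Psi^\pm$ on $Q$, depending only on the instructions in $Q$, such that:
\begin{itemize}
\item[(i)] if the coupling is good and $|\Phi-b|\leqslant e$ on $\partial Q$, then
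\[
\Psi^+-C_1e\ \leqslant\ \Phi-\Harm_Q\Phi+\mu_Q\ \leqslant\ \Psi^-+C_1e\qquad\text{on }Q;
\]
\item[(ii)] if $\|b\|+\|\mu_Q\|+C_1e\leqslant D/4$, then each of $\Psi^\pm$ can be coupled with a copy of $\Phi_Q$ so that, w.o.p., $\|\Psi^\pm-\Phi_Q\|\leqslant3e$ whenever $\|\Phi_Q\|\leqslant D/4$.
\end{itemize}
\end{lemma}

\begin{proof}
Recall that $\psi=G_V(\xi-\bar S_V)$.
For $x\in Q$ let
\[
\xi^\pm(x)=\xi(x)+\sum_{y\in\partial Q,\ y\sim x}\Big(\Big\lfloor\frac{\psi(y)-b(y)}{2d}\Big\rfloor\pm\lceil5e\rceil\Big).
\]
Let $u^\pm$ be the least stable odometers in $Q$ for these loads.
Put $\psi^\pm=G_Q(\xi^\pm-\bar S_Q)$ and $\Psi^\pm=\psi^\pm-u^\pm$.
Since $G_Q(\xi-\bar S_V)=\psi-\Harm_Q\psi$, we have
\begin{equation}
\label{eq:psipm}
\psi^\pm=\psi-\Harm_Qb+\mu_Q+O(e).
\end{equation}
Under the hypothesis of (ii), $\psi^\pm$ takes values in $[D/2,2D]$, and Lemma~\ref{lem:floor} gives (ii).

Under the hypothesis of (i), $u=u^\xi$ is within $4e$ of $\psi-b$ on $\partial Q$.
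This includes the sites outside $V$, where $u$, $\psi$ and $\Phi$ vanish.
So the load in Property~\ref{p:restrict} lies between $\xi^-$ and $\xi^+$, and $u^-\leqslant u\leqslant u^+$ on $Q$.
Now insert $u=\psi-\Phi+O(e)$, $u^\pm=\psi^\pm-\Psi^\pm$, equation~\eqref{eq:psipm} and $\Harm_Qb=\Harm_Q\Phi+O(e)$.
\end{proof}

\begin{lemma}[Mean profiles]
\label{lem:mean}
For every cube $Q\subset V$, $\|\mu_Q\|\leqslant CA$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:local} with $D=C_2(A+\|\mu_Q\|)$, $b=0$ and $e=100A+D^{3/5}$.
If $C_2$ is large, the hypothesis of (ii) holds.
By Markov's inequality, with positive probability the coupling is good, $\|\Phi\|\leqslant100A$ and $\|\Psi^\pm\|\leqslant100A+3e$.
Then (i) gives $\|\mu_Q\|\leqslant C(A+D^{3/5})$.
Since $D\geqslant L^{1/4}$, the term $CD^{3/5}$ is at most $(A+\|\mu_Q\|)/2$ for large $L$.
\end{proof}

The next lemma is deterministic.
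Note that the maximum defining $[w]$ is always attained at a pair with $x\in B_L$ and $|x-x'|\leqslant L$.

\begin{lemma}[Many bad cubes]
\label{lem:blowup}
For every $m$ there is $K\geqslant2$ with the following property.
Let $w$ vanish outside $B_L$, with $|\Lap w|\leqslant1$ in $B_L$.
Let $[w]$ be attained at $x\in B_L$ and $x'$, with $r=|x-x'|\leqslant L$, and suppose that $a=|w(x)-w(x')|\geqslant K^5$.
Then $r>K^2$.
Moreover, if $\ell$ is the power of $2$ in $(r/2K,r/K]$, there are $m$ cubes $Q\subset B_L$ of side $\ell$, at distance at least $\ell$ from each other and at most $Kr$ from $x$, such that
\begin{equation}
\label{eq:bad}
\big|\av{w-\Harm_Qw}_Q\big|\geqslant K^{-3}a .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that there are counterexamples for a sequence $K\to\infty$.
Put
\[
W(z)=\frac{w(x+rz)-w(x)}a,\qquad z\in r^{-1}\Z^d .
\]
Then $|W(z)-W(z')|\leqslant|z-z'|^\eta$, $W(0)=0$, and $|W|=1$ at some point of norm one.
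Pass to a subsequence along which $r$ is constant or tends to infinity, the sets $(B_L-x)/r$ converge to a product $\Omega$ of possibly unbounded intervals, and $W$ converges locally uniformly.
The limit $W_\infty$ is defined on $r^{-1}\Z^d$ or on $\R^d$.
It is $\eta$-H\"older, it is not constant, and it is constant outside $\Omega$.

We claim that $W_\infty$ is harmonic inside $\Omega$.
If $r\leqslant K^2$ along a subsequence, this follows from $r^2|\Lap w|/a\leqslant1/K$.

Otherwise $r>K^2$.
Call a cube $Q\subset B_L$ of side $\ell$ \emph{bad} if it is within distance $Kr$ of $x$ and satisfies~\eqref{eq:bad}.
A maximal family of bad cubes at mutual distance at least $\ell$ has fewer than $m$ members.
Since $\ell/r\to0$, along a further subsequence the rescaled bad cubes accumulate only on a finite set $Z\subset\R^d$.
Let $\varphi=\varphi_{B_\ell}$, which satisfies $\sum\varphi\geqslant c\ell^{d+2}$, and let
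\[
\tilde w(y)=\frac{\sum_z\varphi(z)\,w(y+z)}{\sum_z\varphi(z)}.
\]
Then $|\tilde w-w|\leqslant K^{-\eta}a$.
For $Q=y+B_\ell$, the symmetry of $G_Q$ gives
\[
\sum_z\varphi(z)\,\Lap w(y+z)=\sum_Q(w-\Harm_Qw).
\]
So $r^2|\Lap\tilde w(y)|/a\leqslant C/K$ whenever $Q\subset B_L$ is within distance $Kr$ of $x$ and is not bad.
Therefore $W_\infty$ is weakly harmonic inside $\Omega\setminus Z$.
It is continuous and $d\geqslant2$, so the points of $Z$ are removable.
This proves the claim.

Subtract the exterior value, if $\Omega$ has a boundary, and extend by odd reflections in the faces of $\Omega$.
The result is harmonic on the whole space or lattice and has sublinear growth, so it is constant.
Then $W_\infty$ is constant, a contradiction.
\end{proof}

\begin{prop}
\label{prop:main}
For every $p\geqslant1$ and $L\geqslant2$, $\E[\Phi_L]^p\leqslant C_pH(L/2)^p$.
\end{prop}

\begin{proof}
We may assume that $L$ is large.
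Write $H=H(L/2)$ and $y_0=H\vee A^{9/10}\geqslant cL^{1/4}$.
Let $\Phi'$ be an independent copy of $\Phi$, and let $w=\Phi-\Phi'$.
Fix an integer $m\geqslant5(d+2)$.
In this proof constants may depend on $m$, except for $C_1$.
We show that, for $y\geqslant y_0$, the event
\[
\mathcal E_y=\big\{y\leqslant[w]<2y,\ \|\Phi'\|\leqslant AL^\eta\big\}
\]
satisfies
\begin{equation}
\label{eq:tail}
\Pb(\mathcal E_y)\leqslant C(H/y)^m+CL^{d+2-2\eta m}.
\end{equation}

\emph{Choice of the height.}
Take $D=L^{2\eta}y^{10/9}$.
Then $A\leqslant DL^{-2\eta}$, and on $\mathcal E_y$ both $\|\Phi\|$ and $\|\Phi'\|$ are at most $3DL^{-\eta}$.
Since $y\geqslant cL^{1/4}$, we also have
\begin{equation}
\label{eq:smallnoise}
D^{3/5}=L^{6\eta/5}y^{2/3}=o(yL^{-\eta}).
\end{equation}
Couple $\Phi$ and $\Phi'$ with two independent arrays of instructions, using the flat load of height $D$.
W.o.p., both couplings are good on $\mathcal E_y$.

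\emph{Finding the cubes.}
Let $K$ be given by Lemma~\ref{lem:blowup} for $2m$ cubes.
On $\mathcal E_y$ that lemma applies, because $a\geqslant yL^{-\eta}\to\infty$.
It gives a dyadic $\ell\leqslant L/2$ and $2m$ cubes with
\[
|\av{w-\Harm_Qw}_Q|\geqslant K^{-3}a_\ell,
\qquad\text{where }a_\ell=y(\ell/L)^\eta .
\]
Fix $\theta\in(0,1)$ so small that $e=3\theta^\eta a_\ell$ satisfies $(C_1+3)e\leqslant K^{-3}a_\ell/20$.
By~\eqref{eq:smallnoise}, $e\geqslant D^{3/5}$.

Translate each cube by less than $\theta\ell$, so that its lowest corner is rounded down to the grid $(1,\dots,1)+\lceil\theta\ell\rceil\Z^d$.
The cubes remain disjoint and inside $V$.
Each average changes by at most $4\theta^\eta a_\ell$, so it is still at least $K^{-3}a_\ell/2$ in modulus.
Since
\[
w-\Harm_Qw=(\Phi-\Harm_Q\Phi+\mu_Q)-(\Phi'-\Harm_Q\Phi'+\mu_Q),
\]
for one of the two copies there are $m$ of these cubes with
\begin{equation}
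\label{eq:onecopy}
\big|\av{\Phi-\Harm_Q\Phi+\mu_Q}_Q\big|\geqslant K^{-3}a_\ell/4 .
\end{equation}
We treat the case where this copy is $\Phi$.
The other case is the same, with the guess $b=\Phi-g$ below.

\emph{Counting the guesses.}
The cubes and their boundaries lie in a window of radius $6K^2\ell$ centered at a point of $\ell\Z^d$.
There are at most $C(L/\ell)^d$ such windows.
On the window, $w$ is within $e$ of a function $g$ which is constant on the cells of the grid and takes values in $\theta^\eta a_\ell\Z$.
The window meets at most $C$ cells.
As $[w]<2y$, there are at most $C(L/\ell)^\eta$ possible values of $g$ on one cell, and then at most $C$ on each other cell.
So, for a given $\ell$, the window, the function $g$ and the $m$ cubes come from a deterministic list of at most $C(L/\ell)^{d+1}$ choices, all with $\|g\|\leqslant3y$.
We set $g=0$ outside the window.

\emph{The probability of one choice.}
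Fix a choice, condition on $\Phi'$ with $\|\Phi'\|\leqslant3DL^{-\eta}$, and apply Lemma~\ref{lem:local} to each cube with $b=\Phi'+g$.
The hypothesis of (ii) holds by Lemma~\ref{lem:mean}.
If this is the choice produced above, then~\eqref{eq:onecopy} and (i) give
\[
\max_\pm|\av{\Psi^\pm}_Q|\geqslant K^{-3}a_\ell/5
\]
in each of the $m$ cubes.
Given $\Phi'$, these $m$ events are independent, since the cubes are disjoint.
By (ii) and Markov's inequality, each has probability at most
\[
C\frac{h(\ell)}{a_\ell}+C\frac AD+CL^{-1}
\leqslant C\,\frac Hy\Big(\frac\ell L\Big)^{1/5}+CL^{-2\eta},
\]
where we used $h(\ell)\leqslant H(2\ell/L)^{1/4}$.
Take the $m$-th power, multiply by $C(L/\ell)^{d+1}$, and sum over dyadic $\ell$.
This proves~\eqref{eq:tail}.

\emph{Conclusion.}
We always have $[w]\leqslant CL^3$.
Take $m$ large in terms of $p$ and sum~\eqref{eq:tail} over $y=2^iy_0$ to get
\[
\E\big([w]^p;\ \|\Phi'\|\leqslant AL^\eta\big)\leqslant C_py_0^p .
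\]
The event on the left has probability at least $1/2$.
So some fixed value $f$ of $\Phi'$ satisfies $\E[\Phi-f]^p\leqslant2C_py_0^p$.
As $\Phi$ is centered, $[f]\leqslant\E[\Phi-f]$.
Therefore
\[
\E[\Phi_L]^p\leqslant C_p\big(H(L/2)\vee A(L)^{9/10}\big)^p\qquad\text{for all }L\geqslant2 .
\]
Both $H$ and $A$ are non-decreasing, so the case $p=1$, applied at all scales up to $L$, gives $A\leqslant C(H\vee A^{9/10})$.
Hence $A\leqslant CH$, and the proposition follows.
\end{proof}

This proves Theorem~\ref{theo:limit}(a).

\section{Lower bound for the roughness}
\label{sec:lower}

We prove Theorem~\ref{theo:exponent}.
The idea is that the mean density responds strongly to a change of $q$, while the stabilization of a flat load reads few pins.
The two facts are compatible only if the fluctuations are large.
Throughout, $V=B_L$ and $\varphi=\varphi_V$.

The response estimate needs empty sites everywhere.
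The next proof excludes local patterns, as in Dhar's description of recurrent sandpiles~\cite{Dh} and Wilson's cycle popping~\cite{Wi}.
The sum in~\eqref{eq:pinning} has the form of a pinning partition function for the free field, compare~\cite{BV}.

\begin{lemma}[Full cubes are rare]
\label{lem:full}
If $B\subset V$ is a cube of side $R\geqslant3$, then
\[
\pi_V(S\equiv1\text{ on }B)\leqslant C\log L\cdot\exp(CR^{d-1}-cR^d).
\]
\end{lemma}

\begin{proof}
For $F\subset V$, let $G_V[F]$ be the principal submatrix of $G_V$ indexed by $F$, and put $\Gamma=G_V[B]$.

Take an independent array of instructions on $B$.
Call $v\in\N_0^B$ \emph{closed} if the first $v(x)$ jumps from the sites $x\in B$ all land in $B$, and each $x$ receives exactly $v(x)$ of them.
Call $v$ \emph{erasable} if it is closed and $s(x,v(x))=1$ for all $x\in\supp v$.
Let $\alpha$ be the probability that no $v\neq0$ is erasable.
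We first show that
\begin{equation}
\label{eq:counting}
\pi_V(S\equiv1\text{ on }B)\leqslant q^{|B|}\alpha\det\Gamma .
\end{equation}

For $j\in\{n+1,\dots,2n\}^B$, let $u_j$ and $S_j$ be the odometer and the final configuration for the load $1+j$.
By~\eqref{eq:LL}, $S_j$ has law $\pi_V$.
Suppose that $S_j\equiv1$ on $B$, and let $k=u_j|_B$.
Then $j$ is determined by $k$ and the instructions.
Indeed, $k$ determines $u_j$ outside $B$ by Property~\ref{p:restrict}, and the mass balance on $B$ then determines $j$.

Moreover, the following event $E_k$ occurs: each $x\in B$ has a pin at level $k(x)$, and no nonzero $v\leqslant k$ is erasable for the instructions \emph{read downwards from $k$}.
For if $v$ were erasable, $u_j-v$ would have the same masses as $u_j$ and would be stable, contradicting minimality.
We have $\Pb(E_k)\to q^{|B|}\alpha$ as $\min k\to\infty$.

By Property~\ref{p:green} and the law of large numbers, a.s.\ $u_j|_B=\Gamma j+o(n)$ as $n\to\infty$, uniformly in $j$.
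So, for fixed small $\delta>0$ and with probability tending to one, every $u_j|_B$ lies in the set $K_n$ of integer points within distance $\delta n$ of $\Gamma[n,2n]^B$.
Hence
\[
n^{|B|}\,\pi_V(S\equiv1\text{ on }B)\leqslant\sum_{k\in K_n}\Pb(E_k)+o(n^{|B|}).
\]
Letting $n\to\infty$ and then $\delta\to0$ gives~\eqref{eq:counting}.

Next we bound $\alpha$.
If $v_1$ and $v_2$ are closed, then under $v_1\vee v_2$ each site of $B$ receives at least as many jumps as it sends.
Comparing totals shows that $v_1\vee v_2$ is closed.
It follows that the maximum of two erasable odometers is erasable.

Consider the event that $v$ is erasable and that no nonzero odometer is erasable for the instructions above $v$.
It has probability $\alpha\,\Pb(v\text{ erasable})$.
These events are disjoint for distinct $v$, because if $v_1,v_2$ are both erasable then $v_1\vee v_2-v_1$ is erasable above $v_1$.
Therefore
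\[
\frac1\alpha\geqslant\sum_v\Pb(v\text{ closed})\,q^{|\supp v|}
=\sum_{U\subset B}q^{|U|}(1-q)^{|B\setminus U|}\sum_{\supp v\subset U}\Pb(v\text{ closed}).
\]
MacMahon's master theorem says that, for a matrix $P$ indexed by $U$, the coefficients of $\prod_xa_x^{v(x)}$ in $\prod_x(\sum_yP(x,y)a_y)^{v(x)}$ sum over $v$ to $1/\det(I-P)$.
With $P$ the transition matrix of the walk restricted to $U$, it shows that the inner sum is $\det G_U$.

Let $F_0$ be the inner boundary of $B$, and keep only the terms with $F=B\setminus U\supset F_0$.
For those terms, taking a Schur complement gives $\det\Gamma=\det G_V[F]\det G_U$.
With~\eqref{eq:counting},
\begin{equation}
\label{eq:pinning}
\pi_V(S\equiv1\text{ on }B)\leqslant\bigg(\sum_{F_0\subset F\subset B}\frac{\lambda^{-|F|}}{\det G_V[F]}\bigg)^{-1}.
\end{equation}

For any enumeration $x_1,x_2,\dots$ of $F$,
\[
\det G_V[F]=\prod_iG_{V\setminus\{x_1,\dots,x_{i-1}\}}(x_i,x_i).
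\]
Enumerate the connected set $F_0$ first, so that each site after the first is adjacent to an earlier one.
The first factor is at most $C\log L$, and the others are at most $2d$.
Now pack $N=\lfloor(R-2)/k\rfloor^d$ cubes of side $k\geqslant2$ in $B\setminus F_0$, starting from a corner, and let $F\setminus F_0$ have one point in each.
These points can be enumerated so that each is within distance $2k$ of an earlier point of $F$.
Each then contributes a factor at most $C\log k$.
So the sum in~\eqref{eq:pinning} is at least
\[
\frac{e^{-CR^{d-1}}}{C\log L}\Big(\frac{k^d}{C\lambda\log k}\Big)^N .
\]
Choose $k$ so that the last ratio exceeds $e$.
\end{proof}

Let $X(S)=\sum_x\varphi(x)S(x)$, so that $X-\E X=L^d\av{\Phi_L}_V$ under $\pi_V$.
The mean $\E X$ is a rational function of $q$.

\begin{lemma}[Response to the sleep rate]
\label{lem:response}
$\frac{d}{dq}\E X\geqslant L^{d+2-o(1)}$.
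\end{lemma}

\begin{proof}
Let $a_y(S)$ be the expected number of jumps caused by adding an active particle at $y$ to $S$.
For an occupied site $z$, let $b_z(S)$ be the expected number of jumps caused by forcing the particle at $z$ to jump, and put $b_z(S)=0$ if $z$ is empty.
By Property~\ref{p:green}, each jump decreases $X$ by one in expectation.
Hence $a_y\leqslant CL^{d+2}$, and $\E a_y=\varphi(y)$ by stationarity.

Let $q'<q$.
Stabilize the load $1$ with parameter $q$, delete each pin with probability $1-q'/q$, and continue toppling.
The earlier topplings remain legal, so the result is stationary for $q'$.
The process restarts from the sleeping particles whose pins were deleted.
Letting $q'\uparrow q$ gives
\begin{equation}
\label{eq:russo}
\frac{d}{dq}\E X=\frac1q\sum_z\E b_z .
\end{equation}

Let $R=\lceil(\log L)^{2/3}\rceil$.
Suppose that $S$ has an empty site within graph distance $dR$ of $y$.
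Let $z$ be a nearest one, at distance $n$, and let $S^z=S+\mathbf 1_z$.
In $S^z$, force the particle at $z$ to jump.
With probability at least $(q/2d)^n$ it follows a fixed shortest path to $y$, and each particle that it wakes before reaching $y$ falls asleep again at once.
The configuration is then $S$ with an extra active particle at $y$.
So
\[
b_z(S^z)\geqslant(q/2d)^{n}a_y(S).
\]
This also holds for $n=0$, since then $a_y(S)=(1-q)b_y(S^y)$.
Invariance under addition at $z$ gives $\pi_V(S^z)\geqslant q\,\pi_V(S)$.

If there is no such empty site, then a fixed cube of side $R$ containing $y$ is full.
By Lemma~\ref{lem:full} this fails w.o.p., because $R^d\geqslant(\log L)^{4/3}$.
Summing over $y$,
\[
cL^{d+2}\leqslant\sum_y\E a_y\leqslant e^{CR}\sum_z\E b_z+1 .
\]
Since $e^{CR}=L^{o(1)}$, the lemma follows from~\eqref{eq:russo}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:exponent}]
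Let $Y$ be a bounded variable determined by the instructions up to a stopping odometer $v$.
Suppose that $\sum v$ has an exponential tail, locally uniformly in $q$.
This holds for the odometers below, which count the steps of finite absorbing chains.
Then $\frac d{dq}\E Y$ is the covariance of $Y$ with the score
\[
\frac1{q(1-q)}\sum_x\sum_{k=0}^{v(x)}\big(s(x,k)-q\big).
\]
By the Cauchy--Schwarz inequality and Wald's identity,
\begin{equation}
\label{eq:CR}
\Big|\frac d{dq}\E Y\Big|^2\leqslant C\,\Var(Y)\ \E\sum_x\big(v(x)+1\big).
\end{equation}

Fix $\varepsilon\in(0,1)$.
Write $H=H(L)$ and $D=L^\varepsilon H$, and let $\xi$ be the flat load of height $D$.
Keep $\xi$ fixed as $q$ varies.
The construction in the proof of Lemma~\ref{lem:floor} then defines $X=X(S)$ and $Y=X(S^\xi)$ for all values of the parameter at once.

At our value of $q$, Proposition~\ref{prop:main} shows that $\|\Phi_L\|\leqslant D/4$ w.o.p., so $X=Y$ w.o.p.
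Both variables are bounded by a power of $L$.
They are determined by the auxiliary instructions up to the stopping odometer $f+u^\xi$, whose mean is bounded by a power of $L$.
So~\eqref{eq:CR}, applied to $X-Y$, gives
\[
\frac d{dq}\E X=\frac d{dq}\E Y+o(1).
\]

The variable $Y$ is determined by the instructions up to $u^\xi$.
By Property~\ref{p:green},
\[
\E\sum_xu^\xi(x)=\sum_x\psi(x)+\E(X-Y)\leqslant CDL^d .
\]
By Proposition~\ref{prop:main}, $\Var Y\leqslant CH^2L^{2d}$.
Now~\eqref{eq:CR} and Lemma~\ref{lem:response} give
\[
L^{2d+4-o(1)}\leqslant CH^2L^{2d}\cdot HL^{d+\varepsilon}.
\]
As $\varepsilon$ is arbitrary, $H(L)\geqslant L^{(4-d)/3-o(1)}$.

By its definition, $H(L)\leqslant L^{(\zeta\vee1/4)+o(1)}$.
Since $(4-d)/3>1/4$, we get $\zeta\geqslant(4-d)/3$ and $H(L)\leqslant L^{\zeta+o(1)}$.
The last assertion follows from $h(L)^p\leqslant\E\|\Phi_L\|^p\leqslant C_pH(L)^p$.
\end{proof}

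\section{Scaling limit and remixing}
\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{theo:limit}]
Part (a) was proved in Section~\ref{sec:tight}.

The function $g(t)=t^{-1/4}H(t)=\max_{r\leqslant t}r^{-1/4}h(r)$ is non-decreasing, and it increases only at regular scales.
Proposition~\ref{prop:main} gives $h(r)\leqslant CH(r/2)$, so $g(2t)\leqslant Cg(t)$.
Theorem~\ref{theo:exponent} gives $g(2^J)\geqslant2^{J/12-o(J)}$.
So $g$ increases on at least $cJ$ of the first $J$ dyadic intervals, which is (b).

At regular scales, (a) bounds every moment of $[\Phi_L]/h(L)$.
Tightness follows from the Arzel\`a--Ascoli theorem, and the H\"older bound passes to the limit.
By uniform integrability, so do the identities $\E\Phi_L=0$ and $\E|\av{\Phi_L}_{B_L}|/h(L)=1$.
This is (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:remix}]
Write $V=B_L$ and $H=H(L)$.
Let $\beta(x)$ be the number of neighbors of $x$ outside $V$, so that $G_V\beta=2d$.
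Let $S_0$ be stationary, and let $S_t$ be the state after $t$ rounds, which is also stationary.
Write $\Phi^0,\Phi^t$ for their potentials and $u_t$ for the total odometer.
Then $u_t$ is the least stable odometer for the load $\xi=S_0+t\beta$, when pins are added at level $0$ on the occupied sites of $S_0$.
By Property~\ref{p:green},
\begin{equation}
\label{eq:driven}
u_t=2dt+\Phi^0-\Phi^t+M_{u_t}.
\end{equation}

\emph{Upper bound.}
Put $D=2dt$ and assume that $D\geqslant L^{1/4}$.
Suppose that $\|\Phi^0\|,\|\Phi^t\|\leqslant D/4$.
By~\eqref{eq:driven} and Lemma~\ref{lem:noise}, w.o.p.\ $u_t>0$ on $V$.
Then $u_t$ is also stable without the added pins, so $u_t=u^\xi$ and $S_t=S^\xi$.
Moreover $G_V(\xi-\bar S_V)=D+\Phi^0$, so Lemma~\ref{lem:floor} applies conditionally on $S_0$.
Altogether,
\[
\E\|P^t(S_0,\cdot)-\pi\|_{\mathrm{TV}}\leqslant3\,\Pb(\|\Phi_L\|>D/4)+o(1)\leqslant CH/t+o(1).
\]

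\emph{Lower bound.}
Let $L$ be regular and $t\leqslant H/8d$.
By~\eqref{eq:driven}, Lemma~\ref{lem:noise} and Theorem~\ref{theo:limit}(a), $\|M_{u_t}\|/H\to0$ in probability.
Since $u_t\geqslant0$, it follows that
\[
\Pb\big(\av{\Phi^t-\Phi^0}_V\geqslant H/2\big)\to0 .
\]
For two independent samples, the same difference is symmetric, has first absolute moment at least $h(L)=H$, and has second moment at most $CH^2$.
By the Paley--Zygmund inequality it exceeds $H/2$ with probability at least some $\varepsilon_0>0$.
The quantity $\E\|P^t(S_0,\cdot)-\pi\|_{\mathrm{TV}}$ is the distance between the law of $(S_0,S_t)$ and $\pi\otimes\pi$.
Hence $T_L(\varepsilon)>H/8d$ for $\varepsilon<\varepsilon_0$ and large regular $L$.

The maximum defining $H(L)$ is attained at a regular scale, and $\zeta>1/4$.
So the upper limit defining $\zeta$ is unchanged if we restrict it to regular scales.
This gives the exponent of $T_L$.

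\emph{Avalanches.}
Take $f\in C_c^\infty((0,1)^d)$ equal to $1$ on $[\frac14,\frac34]^d$, and let $N(S)=\sum_xf(\frac x{L+1})S(x)$.
Summation by parts and Theorem~\ref{theo:limit}(a) give $\E|N-\E N|\leqslant CL^{d-2}H$.
Add $k$ particles at the center, one at a time.
If no jump occurs at distance $L/8$ or more, then $N$ increases by exactly $k$.
For $k=\lceil4CL^{d-2}H\rceil$ this has probability at most $1/2$.
The $k$ avalanches have the same law, so each reaches that distance with probability at least $1/2k$.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

The proof of Proposition~\ref{prop:main} works in every dimension $d\geqslant2$, but it only has content when $h$ grows polynomially.
This is why the results stop at $d=3$.
In dimension one, points are not removable and the jump noise is larger, so the argument does not apply as it stands.
\bigskip

Some \emph{Generalizations} look accessible, but we have not carried them out.
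Section~\ref{sec:tight} uses only monotonicity, independence of the instructions at distinct sites, and the exact sampling property~\eqref{eq:LL}.
It should extend to other symmetric jump distributions, and to the stochastic sandpile once a substitute for~\eqref{eq:LL} is in place.
Section~\ref{sec:lower} uses the pins in a more specific way.
\bigskip

We end with \emph{Open Problems}.

We expect that $h(L)\asymp H(L)$ at all scales, that the limit $\Phi_\infty$ is unique, and that its law does not depend on $\lambda$.
None of this is proved here.

Our method gives no upper bound beyond the trivial $\zeta\leqslant2$.
By Theorems~\ref{theo:limit} and~\ref{theo:exponent}, the inequality $\zeta<(4-d)/2$ would imply hyperuniformity of all smooth linear statistics.
It is a statement about the first absolute moment of a single one of them.

Finally, Theorem~\ref{theo:remix} gives one half of the predicted relation between fluctuations and avalanches.
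The other half is that an avalanche reaches a macroscopic distance with probability at most $L^{-(d-2+\zeta)+o(1)}$.
It would require showing that the mass is carried to the boundary by rare macroscopic avalanches, and not by many thin ones.

\end{document}
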